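# Deciding Sentences over the Algebraic Integers in Triply Exponential Alternating Time

Claude

*Autonomous unpublished manuscript*

## 1 Introduction and Main Results

We determine the complexity of the first-order theory of $\overline{\mathbb Z}$, the ring of all algebraic integers. This theory has been known to be decidable since 1988 [vdD88]. To our knowledge, it was not known whether a tower of exponentials of fixed height bounds the running time. We show that three exponentials of alternating time are both sufficient and necessary.

Our sentences are built from $0,1,+,-,\times,=$, the connectives $\wedge,\vee,\neg$, and quantifiers. Throughout, $L$ is the length of the input. A quantity is **2-exponential** if it is at most $2^{2^{L^{O(1)}}}$, and **3-exponential** if its logarithm is 2-exponential. Let $\mathbf A_3$ be the class of languages accepted by alternating Turing machines in 3-exponential time with $L^{O(1)}$ alternations.

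**Theorem 1.** *The truth in $\overline{\mathbb Z}$ of a sentence with $n$ quantifiers can be decided in 3-exponential time with at most $n$ alternations. In particular, the theory of $\overline{\mathbb Z}$ is decidable in 3-exponential space, and is thus elementary recursive.*

**Theorem 2.** *Every language in $\mathbf A_3$ has a polynomial-time many-one reduction to the theory of $\overline{\mathbb Z}$.*

So **the theory of $\overline{\mathbb Z}$ is $\mathbf A_3$-complete**. By the time hierarchy theorem, there is an $\varepsilon>0$ such that every decision procedure needs time $2^{2^{2^{L^\varepsilon}}}$ for infinitely many $L$.

Our algorithm uses a quantitative elimination step that works at all primes at once. A **valued field** will always mean an algebraically closed field of characteristic $0$ with a non-trivial valuation $|\cdot|$, of any rank and any residue characteristic. For a finite set $\mathcal Q$ of integer polynomials, the **$\mathcal Q$-pattern** of a point records which inequalities $|f|\le|g|$ hold there, for $f,g\in\mathcal Q\cup\{0,1\}$. The **size** of $\mathcal Q$ is the bit length of its dense encoding.

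**Theorem 3.** *Given $\mathcal Q\subset\mathbb Z[u_1,\dots,u_l,z]$ of size at most $B\ge4$, one can compute $\mathcal Q'\subset\mathbb Z[u_1,\dots,u_l]$ with the following property. From the $\mathcal Q'$-pattern of a point $u$ over any valued field $K$, one can list the $\mathcal Q$-patterns of the points $(u,z)$, $z\in K$. Both computations take time $2^{((l+1)\log B)^{O(1)}}$.*

Theorems 1 and 2 are proved in Section 2, and Theorem 3 in the appendix.

### 1.1 Related Results Over $\overline{\mathbb Z}$

Following work of Cantor and Roquette [CR84], Rumely [Rum86] proved a local-global principle over $\overline{\mathbb Z}$ and deduced that Hilbert's Tenth Problem is solvable there. Van den Dries [vdD88] extended this to arbitrary sentences, and axiomatic treatments followed in [DM90, PS90]. By contrast, the ring of totally real algebraic integers is undecidable [Rob62], as is the ring of integers of every abelian extension of $\mathbb Q$ [MRS26].

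The best earlier upper bound we know for $\overline{\mathbb Z}$ is primitive recursive (see [Raz19]). The best earlier lower bound we know is the singly exponential one inherited from algebraically closed fields [FR74]. For comparison, Presburger arithmetic is complete for the 2-exponential analogue of $\mathbf A_3$ [Ber80].

Like the earlier procedures, ours combines the local-global principle with quantifier elimination in valued fields [Rob56], in the spirit of Feferman and Vaught [FV59]. The difficulty is that one must pass to splitting fields. Doing so once per quantifier, for all the polynomials produced by elimination, leads to a tower of growing height. Our main observation (Lemmas 3 and 4) is that only the polynomials of one cylindrical decomposition over $\mathbb C$ ever need to be split.

Several of our tools are standard. The projection operator is essentially that of Collins [Col75]. We name a point of a finite set by the value of a linear form with coefficients $c,c^2,\dots$, as is usual in univariate reduction (see, e.g., [Roj00]). Theorem 3 combines Newton polygons, used for this purpose in [KLP03], with an analogue of the sign determination of [BKR86].

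### 1.2 An Example with Three Quadratics

Consider the assertion that $Z^2-Z-a$ has a root divisible by $2$. For even $a$ it holds in the localization of $\overline{\mathbb Z}$ at every maximal ideal. It holds in $\overline{\mathbb Z}$ for $a=2$. However, it fails for $a=4$: the two primes of $\mathbb Q(\sqrt{17})$ above $2$ select different roots. So an algorithm must keep track of which root does what at each prime.

Now take $a=4,8,10$, and fix a root $\rho_a$ of each quadratic. The discriminants $17,33,41$ are independent modulo squares. Hence, as $\mathfrak m$ ranges over the maximal ideals above $2$, the set $\{a\mid\rho_a\in\mathfrak m\}$ ranges over all $8$ subsets of $\{4,8,10\}$. An algebraic integer, through the ideals containing it, can then name any of the $256$ families of such subsets. Short formulas can describe doubly exponentially many quadratics, and this accounts for the third exponential.

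## 2 Proofs of Our Results Over $\overline{\mathbb Z}$: Theorems 1 and 2

### 2.1 Frames, Types, and States

Write the input as $Q_1x_1\cdots Q_nx_n\,\varphi$, with $\varphi$ a Boolean combination of equations $f=0$. Let $\mathcal P_n$ consist of these $f$ and $x_n$. Given $\mathcal P_k$, view its members as polynomials in $x_k$, and let $N_k$ be the sum of their degrees. Let $\mathcal P_{k-1}$ consist of:

- the variable $x_{k-1}$ (if $k>1$), and the coefficients of all $f\in\mathcal P_k$;
- the principal subresultant coefficients of all pairs $(f,g)$ and $(f,\partial f/\partial x_k)$, where $f,g$ are truncations of members of $\mathcal P_k$;
- the polynomials $f(x_1,\dots,x_{k-1},j)$, for $f\in\mathcal P_k$ and $1\le j\le N_k+1$.

These sets can be computed in 2-exponential time.

Let $K$ be algebraically closed of characteristic $0$. The **cell** of $a\in K^k$ records which members of $\mathcal P_0,\dots,\mathcal P_k$ vanish at $a$. For $k<n$, the **roots over $a$** are the roots of those $f(a,\cdot)$, $f\in\mathcal P_{k+1}$, which are not identically zero. They include $0$. Let $U_a$ be their complement in the affine line, and let $j(a)$ be the least positive integer in $U_a$.

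The cell of $a$ determines $j(a)$, the degree and number of distinct roots of each $f(a,\cdot)$, and the degrees of their pairwise gcds. All points $(a,b)$ with $b\in U_a$ lie in the same cell.

The **root children** of $a$ are the points $(a,\rho)$, with $\rho$ a root over $a$. Its **free child** is $(a,j(a))$. Iterating down to level $n$ gives the **tree of $a$**. It has at most $M$ nodes, where $M$ is 2-exponential.

A **shape** is an abstract rooted tree with at most $M$ numbered nodes, each marked by a cell, and with one child of each internal node declared free. The number of shapes is 3-exponential. A **frame over $a$**, of level $k$, is an isomorphism from a shape to the tree of $a$ respecting these markings. We identify it with the point $y=(a;y_1,y_2,\dots)$, where $y_i$ is the last coordinate of the $i$th node below the top. There are at most $M!$ frames of a given shape over $a$.

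Each child of the top node gives a **subframe**, and we write $y_*$ for the one at the free child. The frames with the shape of $y_*$ over the points $(a,b)$, $b\in U_a$, form a curve. Let $\Gamma_y$ be its connected component through $y_*$. By the next lemma, $\Gamma_y$ is a smooth irreducible curve, finite and étale over $U_a$.

**Lemma 1.** *Let $C$ be a smooth connected variety over $K$, and let $a:C\to\mathbb A^k$ take all its values in one cell.*

1. *The frames of a given shape over the points $a(t)$ form a finite étale cover of $C$, possibly empty.*
2. *Let $y$ be a section of this cover. Let $b$ be a regular function with $b(t)\in U_{a(t)}$ for all $t$, and let $\gamma$ be a regular family of frames over $(a,b)$. Then $\gamma(t)\in\Gamma_{y(t)}$ holds for all $t$ or for none.*

**Proof.** The leading coefficients of the non-zero $f(a,\cdot)$ are units on $C$. So the distinct roots are regular functions on the normalization of $C$ in their splitting field. Two of them cannot agree at a point, since this would lower the number of distinct roots of some $f$ or raise the degree of some gcd. The roots thus split over a finite étale cover of $C$, and there each child stays in one cell. Induction on $n-k$ gives (1).

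For (2) we may take $K=\mathbb C$. The roots are disjoint sections, so the $U_{a(t)}$ form a topological fibre bundle over $C$. By (1), the frames over its total space form a covering space, and hence another fibre bundle over $C$. Whether the sections $\gamma$ and $y_*$ lie in the same component of the fibre is therefore locally constant. ∎

Put $\ell_c(y)=\sum_i c^iy_i$. We call $(a,c,\theta)$ a **code** of $y$ if $y$ is the only frame of its shape over $a$ with $\ell_c(y)=\theta$. For a given $y$, all but at most $M\cdot M!$ values of $c$ yield a code.

**Lemma 2.** *For every shape, one can compute in 3-exponential time quantifier-free formulas, in the language of rings, expressing each of the following over all $K$:*

1. *$(a,c,\theta)$ is a code;*
2. *$(a,c,\theta)$ codes a frame $y$, and $(a,b,c',\theta')$ codes a specified subframe of $y$;*
3. *$(a,c,\theta)$ codes a frame $y$, and $(a,b,c',\theta')$ codes a point of $\Gamma_y$.*

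We prove this in Section 2.4.

Now let $(K,v)$ be a valued field, with valuation ring $O_v$. The **type** $\tau_v(y)$ of a frame over $a\in K^k$ is defined by downward induction on $k$. It consists of:

- the shape of $y$;
- for $k\ge1$, whether $a_k\in O_v$ (if so, the type is **integral**);
- for $k<n$, the types of the subframes, and the set $\{\tau_v(\gamma)\mid\gamma\in\Gamma_y(K)\}$.

For a type $\sigma$, we write $\sigma_i$ and $\sigma_*$ for the types of the subframes, and $E(\sigma)$ for the last set.

There are finitely many types, and by Lemma 2 each is first-order definable. By quantifier elimination ([Rob56], or Theorem 3), each is defined in all valued fields by one Boolean combination of inequalities $|f(y)|\le|g(y)|$, with $f,g$ integer polynomials. In particular, types are preserved by extensions of valued fields.

A frame $y$ over $\overline{\mathbb Q}$ has a type $\tau_{\mathfrak m}(y)$ at each maximal ideal $\mathfrak m$ of $\overline{\mathbb Z}$. It also has a type $\tau_\infty(y)$, taken in any valued field whose valuation is trivial on $\overline{\mathbb Q}$. A non-zero algebraic number is a unit above almost every prime. Hence $\tau_{\mathfrak m}(y)=\tau_\infty(y)$ above all but finitely many primes. The **state** of $y$ is
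$$\bigl(\Sigma(y),\tau_\infty(y)\bigr),\qquad\text{where }\Sigma(y)=\{\tau_{\mathfrak m}(y)\mid\mathfrak m\text{ maximal}\}.$$

From a state $(\Sigma,\omega)$ of level $k<n$ we allow two kinds of move.

**Root move.** Choose a root child $i$ such that $\sigma_i$ is integral for all $\sigma\in\Sigma$. Pass to $(\{\sigma_i\mid\sigma\in\Sigma\},\omega_i)$.

**Free move.** Pass to $(\Sigma',\omega_*)$, where $\Sigma'$ is any set of integral types with
$$\omega_*\in\Sigma'\subseteq\bigcup_{\sigma\in\Sigma}E(\sigma),\qquad \Sigma'\cap E(\sigma)\ne\emptyset\ \text{ for all }\sigma\in\Sigma.$$

**Theorem 4.** *Let $y$ be a frame over $a\in\overline{\mathbb Z}^k$, with $k<n$. The root moves from its state lead exactly to the states of its subframes at root children $(a,\rho)$ with $\rho\in\overline{\mathbb Z}$. The free moves lead exactly to the states of the points of $\Gamma_y(\overline{\mathbb Q})$ lying over some $b\in\overline{\mathbb Z}$.*

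We prove this in Section 2.3.

### 2.2 The Proof of Theorem 1

The algorithm is as follows.

**Step 0.** Compute the $\mathcal P_k$, and the formulas of Lemma 2 for all shapes. Use the variables $x_1,\dots,x_k,c_k,\theta_k$ for codes of level $k$.

**Step 1.** Find a shape of level $0$, an integer $c$, and an irreducible $h\in\mathbb Z[\theta]$ whose roots give codes $(c,\theta)$. Let $y_0$ be the frame coded by one root. Let $\mathcal Q$ consist of the polynomials in the formulas of Step 0, together with $x_1,\dots,x_n$, $c_0-c$, and $h(\theta_0)$.

**Step 2.** Use Theorem 3 to eliminate $\theta_n,c_n,x_n,\dots,\theta_0,c_0$ in turn, ending with a finite set of integers. List its $p$-adic patterns, over all primes $p$. Restore the variables one at a time, listing all extensions of each pattern. This gives a forest of patterns.

**Step 3.** Working upward from the leaves, compute the type of every frame coded at a node of the forest. Read off the state of $y_0$.

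**Step 4.** From this state make $n$ moves, choosing the $k$th existentially or universally according to $Q_k$. Accept if $\varphi$ holds on the final cell.

In Step 1, some positive $c\le M\cdot M!+1$ works. The valid $\theta$ form a finite set, so they are roots of non-zero polynomials occurring in formula (1) of Lemma 2. We find $h$ by factoring these [LLL82].

In Step 2, write the non-zero integers, up to sign, as products of powers of pairwise coprime integers. This takes polynomial time [BDS93]. All primes dividing one member of the coprime base give the same pattern, which can be read from the exponents. All other primes give the pattern of the trivial valuation.

In Step 3, a node of level $k$ tells us for which shapes it is a code, and whether $x_k$ is integral. Every frame has a code. So formulas (2) and (3) of Lemma 2 pick out, among the descendants of level $k+1$, the types of the subframes and of the points of $\Gamma_y$. The maximal ideals above a prime are conjugate. Thus $\Sigma(y_0)$ is the set of types found at the nodes with $c_0=c$ and $h(\theta_0)=0$, and the trivial pattern gives $\tau_\infty(y_0)$.

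Every $b\in\overline{\mathbb Z}$ is either a root over $a$ or lies under a point of $\Gamma_y(\overline{\mathbb Q})$. By Theorem 4 and downward induction on $k$, the machine accepts from the state of a frame over $a\in\overline{\mathbb Z}^k$ exactly when $Q_{k+1}x_{k+1}\cdots Q_nx_n\,\varphi$ holds at $a$. The case $k=0$ proves correctness.

It remains to bound the time. The logarithm $\beta$ of the size of $\mathcal Q$ is 2-exponential. Each of the $3n+2$ eliminations replaces $\beta$ by $(n\beta)^{O(1)}$. We end with $(n\beta)^{2^{O(n)}}$, which is still 2-exponential. So Steps 0–3 take deterministic 3-exponential time. Each move in Step 4 chooses a child, or a subset of the types already computed. ∎

### 2.3 The Proof of Theorem 4

We first show that types are constant on discs of residue characteristic $0$.

Let $K$ be algebraically closed, and let $O$ be a valuation ring of $K$ with maximal ideal $\mathfrak n$ and residue characteristic $0$. Let $A$ be the henselization of $O[t]$ at $(\mathfrak n,t)$, and put $\mathbb D=\operatorname{Spec}(A\otimes_OK)$. Each $s\in\mathfrak n$ gives a $K$-point $t=s$ of $\mathbb D$. The scheme $\mathbb D$ is a filtered limit of smooth connected affine curves. A family of frames on $\mathbb D$ will mean one pulled back from such a curve, so Lemma 1 applies. We need two facts.

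**(D1)** *Every finite étale cover of $\mathbb D$ is trivial.* This is the local 1-asphericity of smooth morphisms in residue characteristic $0$ [SGA4, Exp. XV, Thm. 2.1], applied to $\mathbb A^1_O\to\operatorname{Spec}O$.

**(D2)** *Every unit on $\mathbb D$ lies in $K^\times A^\times$.* Indeed, $A_{\mathfrak nA}$ is ind-étale over the Gauss valuation ring of $K(t)$, so it is a valuation ring with the value group of $O$. For $g\notin\mathfrak nA$, the ring $A/gA$ is flat over $O$ [EGA, IV.11.3.7]. So $g$ is a non-zero-divisor on $A/cA$ for every $c\in O$, and therefore $(A\otimes K)\cap A_{\mathfrak nA}=A$. Now scale the given unit to be a unit of $A_{\mathfrak nA}$.

**Lemma 3.** *Let $v$ be a non-trivial valuation on $K$ with $O_v\subseteq O$ or $O\subseteq O_v$. For any family of frames $y$ on $\mathbb D$, the type $\tau_v(y(s))$ is independent of $s\in\mathfrak n$.*

**Proof.** In both cases $1+\mathfrak n\subseteq O_v^\times$. We use downward induction on the level $k$.

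Since $x_k\in\mathcal P_k$, the coordinate $a_k$ is either zero or a unit on $\mathbb D$. By (D2), its values differ by factors in $1+\mathfrak n$, so its integrality is constant. The types of the subframes are constant by induction.

Now fix $s_0\in\mathfrak n$ and $\gamma_0\in\Gamma_{y(s_0)}(K)$, lying over $b_0$. Among the roots, which are functions on $\mathbb D$, choose $\rho$ with $\rho(s_0)$ nearest to $b_0$ in the valuation of $O$. Set
$$b=\rho+b_0-\rho(s_0).$$
Then $b-\rho$ is a non-zero constant. For any other root $\rho'$, (D2) gives $\rho-\rho'=\delta u$, where $\delta=(\rho-\rho')(s_0)$ and $u-1$ lies in the maximal ideal of $A$. Hence
$$b-\rho'=\bigl(b_0-\rho'(s_0)\bigr)+\delta(u-1).$$
Our choice of $\rho$ gives $\delta/(b_0-\rho'(s_0))\in O$. So $b-\rho'$ is a unit on $\mathbb D$.

Thus $(a,b)$ stays in one cell. By Lemma 1(1) and (D1), $\gamma_0$ extends to a family of frames $\gamma$ over $(a,b)$. By Lemma 1(2), $\gamma(s)\in\Gamma_{y(s)}$ for all $s$. By induction, $\gamma(s)$ has the type of $\gamma_0$. So every type on $\Gamma_{y(s_0)}$ occurs on every $\Gamma_{y(s)}$. Since $s_0$ was arbitrary, the lemma follows. ∎

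Fix $y$ as in Theorem 4 and put $\Gamma=\Gamma_y$. A point of $\Gamma$ over $b$ is **good** at a valuation if $b$ is integral and $b-\rho$ is a unit for every root $\rho$ over $a$.

**Lemma 4.**

1. *For each $\mathfrak m$, every type in $E(\tau_{\mathfrak m}(y))$ is taken at infinitely many points of $\Gamma(\overline{\mathbb Q})$.*
2. *Every $\gamma\in\Gamma(\overline{\mathbb Q})$ satisfies $\tau_\infty(\gamma)=\tau_\infty(y_*)$.*
3. *For $\mathfrak m$ above all but finitely many primes, every point of $\Gamma(\overline{\mathbb Q})$ good at $\mathfrak m$ has type $\tau_\infty(y_*)$ at $\mathfrak m$.*

**Proof.** Suppose $O\supseteq\overline{\mathbb Q}$ and $b_0\in U_a(\overline{\mathbb Q})$. Then $b_0+t$ maps $\mathbb D$ into $U_a$, and by (D1) the pull-back of $\Gamma$ is a disjoint union of sections. We apply Lemma 3 to these sections, for three choices of $O$ and $v$.

For (1), let $K$ be the algebraic closure of $\overline{\mathbb Q}(s)$, and let $O$ extend the $s$-adic valuation. Its residue field is $\overline{\mathbb Q}$. Let $v$ be its composite with the $\mathfrak m$-adic valuation. The section through a given $\gamma\in\Gamma(\overline{\mathbb Q})$ yields infinitely many $K$-points of type $\tau_{\mathfrak m}(\gamma)$. By model completeness, there are infinitely many over $\overline{\mathbb Q}$.

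Next let $v$ be trivial on $\overline{\mathbb Q}$, and let $\gamma$ be a good point over $b$. If the residue of $b$ is transcendental over $\overline{\mathbb Q}$, then $\gamma$ is a generic point of $\Gamma$ and $v$ is trivial on $\overline{\mathbb Q}(\gamma)$. All such points, in all such fields, have one type $\eta$. Otherwise $b$ reduces to some $b_0\in U_a(\overline{\mathbb Q})$. Taking $O=O_v$, we then find that $\gamma$ has the type $\tau_\infty(\gamma_0)$ of some $\gamma_0\in\Gamma(\overline{\mathbb Q})$.

Finally, let $\gamma_0\in\Gamma(\overline{\mathbb Q})$ be arbitrary, lying over $b_0$. Choose a valued field in which $v$ is trivial on $\overline{\mathbb Q}(s)$, with $s$ transcendental. Composing $v$ with a valuation of its residue field, choose $O$ with $\overline{\mathbb Q}\subset O\subset O_v$ and $s\in\mathfrak n$. The section through $\gamma_0$ has type $\eta$ at $t=s$. So $\tau_\infty(\gamma_0)=\eta$, which proves (2).

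We have shown that all good points have type $\eta$ whenever $v$ is trivial on $\overline{\mathbb Q}$. This is a first-order condition on the coordinates of $y$. By quantifier elimination it holds above almost every prime, which proves (3). ∎

We use the following case of Moret-Bailly's form of Rumely's theorem.

**Theorem 5** [MB89, Thm. 1.3]. *Let $F$ be a number field, $P$ a finite set of finite primes of $F$, and $R$ the ring of $P$-integers. Let $X$ be an integral affine scheme of finite type which surjects onto $\operatorname{Spec}R$, with smooth and geometrically irreducible generic fibre. For $\mathfrak p\in P$, let $F'_{\mathfrak p}/F_{\mathfrak p}$ be finite Galois, and let $\Omega_{\mathfrak p}\subseteq X(F'_{\mathfrak p})$ be non-empty, open and Galois-stable. Then $X$ has a point over the integral closure of $R$ in $\overline{\mathbb Q}$ whose $\mathfrak p$-adic conjugates all lie in $\Omega_{\mathfrak p}$, for every $\mathfrak p\in P$.* ∎

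We can now prove Theorem 4. The assertion on root moves holds because an algebraic number lies in $\overline{\mathbb Z}$ exactly when it is integral at every $\mathfrak m$.

Let $\gamma\in\Gamma(\overline{\mathbb Q})$ lie over $b\in\overline{\mathbb Z}$. Each $\tau_{\mathfrak m}(\gamma)$ is integral and lies in $E(\tau_{\mathfrak m}(y))$. By Lemma 4(2), $\tau_\infty(y_*)=\tau_\infty(\gamma)\in\Sigma(\gamma)$. So the state of $\gamma$ is reached by a free move.

Conversely, let $\Sigma'$ be allowed by a free move. Choose a number field $F$ over which $y$ and $\Gamma$ are defined. Then $\tau_{\mathfrak m}(y)$ depends only on the prime $\mathfrak p$ of $F$ below $\mathfrak m$. Choose a finite set $P$ containing:

- the primes excluded in Lemma 4(3);
- the primes at which some root over $a$ is not integral;
- for each $\sigma\in\Sigma(y)$, a prime with $\tau_{\mathfrak p}(y)=\sigma$.

After passing to an extension of $F$ in which these primes split sufficiently, each $\sigma\in\Sigma(y)$ occurs for at least $|\Sigma'|$ members of $P$. We can thus assign to each $\mathfrak p\in P$ a type $\sigma'_{\mathfrak p}\in\Sigma'\cap E(\tau_{\mathfrak p}(y))$, using every element of $\Sigma'$.

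Consider the polynomials that define the types and do not vanish identically on $\Gamma$. Away from their finitely many zeros, types are locally constant on $\Gamma$. Let $\Omega_{\mathfrak p}$ be the set of points of type $\sigma'_{\mathfrak p}$ avoiding these zeros, over a large Galois extension $F'_{\mathfrak p}$. It is open and Galois-stable, and it is non-empty by Lemma 4(1).

Apply Theorem 5 to the normalization in $\Gamma$ of $\operatorname{Spec}R[b,\prod_\rho(b-\rho)^{-1}]$. We obtain $\gamma\in\Gamma(\overline{\mathbb Q})$ with the assigned types above $P$. Elsewhere $\gamma$ is good, so it has type $\tau_\infty(y_*)\in\Sigma'$. Thus $\Sigma(\gamma)=\Sigma'$. All these types are integral, so $b\in\overline{\mathbb Z}$. ∎

### 2.4 The Proof of Lemma 2

We use the following bound [CG84, FGM90]. A prenex formula of length $\Lambda$, with $\nu$ variables, $r$ quantifier blocks and degrees at most $D$, can be made quantifier-free over algebraically closed fields of characteristic $0$ in time $(\Lambda D)^{\nu^{O(r)}}$.

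Being a frame of a given shape is expressed by a universal formula of 2-exponential length. It says that each node lies in its marked cell, that the root children are distinct and exhaust the roots, and that the free child has the prescribed value. So (1) and (2) are expressed with $O(1)$ blocks and 2-exponentially many variables, and the cited bound applies.

For (3), it suffices to express that two frames $\gamma_1,\gamma_2$ with the shape of $y_*$, over $b_1,b_2\in U_a$, lie on the same component. Put
$$Z_{a,e}=\{(b,\ell_e(\gamma))\mid b\in U_a,\ \gamma\text{ a frame of this shape over }(a,b)\}.$$
This is a closed curve in $U_a\times\mathbb A^1$, with no vertical components. As above, we obtain a quantifier-free definition of it in the variables $a,e,b,\theta$. Let $\mathcal G$ consist of the polynomials in this definition and all their $\theta$-derivatives. Let $\Delta$ bound their degrees.

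Each component of $Z_{a,e}$ is a component of the zero set of a polynomial in the definition, after specializing $a$ and $e$. Differentiating, we find $G\in\mathcal G$ that vanishes on the component, with $G_\theta\ne0$ at its general point.

Suppose $G(p)=0\ne G_\theta(p)$, and let $W(G,p)$ be the irreducible component of the plane curve $G=0$ through $p$. Put $\partial=G_\theta\partial_b-G_b\partial_\theta$. By Bézout's theorem, a polynomial $H$ of degree at most $\Delta$ vanishes on $W(G,p)$ exactly when $\partial^iH(p)=0$ for $0\le i\le\Delta^2$. So $p'\in W(G,p)$ exactly when evaluation at $p'$ lies in the span of these linear functionals.

This is an equality between the ranks of two matrices with polynomial entries. By [Mul87], the rank of a matrix is read from which coefficients of an associated characteristic polynomial vanish. We thus obtain a quantifier-free formula for $p'\in W(G,p)$ in 3-exponential time.

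Now $\gamma_1$ and $\gamma_2$ lie on the same component if and only if there are $e$, $p$ and $G\in\mathcal G$ such that:

- $\ell_e$ is injective on the frames of this shape over $(a,b_1)$, and on those over $(a,b_2)$;
- $G(p)=0\ne G_\theta(p)$, and $W(G,p)$ contains both points $(b_i,\ell_e(\gamma_i))$;
- every point of $W(G,p)$ over $U_a$ lies in $Z_{a,e}$.

Necessity follows by choosing $e$ and $p$ generally. For sufficiency, the last condition makes $W(G,p)$, over $U_a$, the image of one component of the cover. The first two conditions then force that component to contain both $\gamma_i$.

The conditions on $\ell_e$ can be expressed in terms of codes, as in (1) and (2). What remains is a formula of 3-exponential length with $O(n)$ variables and $O(1)$ blocks. One more elimination completes the proof. ∎

### 2.5 The Proof of Theorem 2

Fix a language in $\mathbf A_3$, a one-tape alternating machine for it, and an input $w$. Choose $m=|w|^{O(1)}$ so that, with $N=2^{2^m}$, the machine makes fewer than $2^N$ steps and fewer than $m$ alternations.

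**A large finite set.** We use the doubling device of [FR74, DH88]. Let $\pi_0(x,y)$ say $y=x^2$, and let $\pi_{i+1}(x,y)$ be
$$\exists z\,\forall p\,\forall q\ \bigl[\bigl((p,q)=(x,z)\vee(p,q)=(z,y)\bigr)\rightarrow\pi_i(p,q)\bigr].$$
Then $\pi_m(x,1)$ has polynomial length and defines the set $S$ of $N$th roots of unity. Put $U=S\cup(3+S)$, a disjoint union. For a parameter $\kappa$ and $u\in U$, put
$$q_u(Z)=Z^2-Z-2(\kappa+u).$$
Let $V$ be the finite definable set consisting of $U$ and the roots of all the $q_u$.

We can choose $\kappa\in\mathbb Z$ so that the discriminants $1+8\kappa+8u$ are independent modulo squares in $\mathbb Q(S)$. To see this, take distinct odd primes $p_u$ that split completely in $\mathbb Q(S)$ and are prime to all non-zero differences in $U$. Fix $\mathfrak p_u\mid p_u$. By the Chinese Remainder Theorem, we can give each $1+8\kappa+8u$ valuation $1$ at $\mathfrak p_u$. The other discriminants are then units at $\mathfrak p_u$.

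**Relations on $V$.** Here we use Gödel's coding, in the manner of [Rob62]. There are parameters $e_0,e_1,e_2$ such that the numbers
$$\mu(v,v')=e_0+e_1v+e_2v',\qquad(v,v')\in V^2,$$
are pairwise coprime non-units. Indeed, choose $\lambda\in\mathbb Z$ making $v+\lambda v'$ injective on $V^2$. Choose a positive integer $d$ divisible by all non-zero differences of its values. Take $e_1=d$, $e_2=d\lambda$, and $e_0\equiv1\pmod d$ large.

An element $x$ now codes the relation $\{(v,v')\mid\mu(v,v')\text{ divides }x\}$. Every relation is coded by the product of its $\mu$'s. So we can quantify over subsets of $V$ and binary relations on $V$. We take as further parameters a linear order on $S$ and a function $\rho$ selecting a root $\rho(u)$ of each $q_u$.

**Families of subsets.** Say that $z$ **represents** $T\subseteq U$ if $z$ is a non-unit dividing $\rho(u)$ for all $u\in T$, and dividing $1-\rho(u)$ for all $u\in U\setminus T$.

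For our choice of $\kappa$, every $T$ has a representative. A maximal ideal above $2$ contains exactly one of the roots $\rho(u),1-\rho(u)$ of each $q_u$. The Galois group over $\mathbb Q(S)$ interchanges the two roots independently for each $u$. So some conjugate ideal contains all the required elements. Finitely generated ideals of $\overline{\mathbb Z}$ are principal, so these elements have a common non-unit divisor.

Representatives of different subsets are coprime. Let $x$ code the family of those $T$ having a representative that divides $x$. Given any family, choose one representative for each member. Their product codes exactly that family. So we can quantify over all families of subsets of $U$.

**The sentence.** Using the order on $S$, read subsets of $S$ as the binary numbers $0,\dots,2^N-1$. Equality and successor are then definable. A subset of $U$ is a pair of such numbers, so an element of $\overline{\mathbb Z}$ codes an arbitrary binary relation on them.

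The space-time table of one existential or universal phase of the machine is given by a fixed number of such relations. As in [Sto76], a formula of polynomial length says that the table is legal and starts from $w$, or from the end of the preceding phase. Quantifying over the at most $m$ tables in turn gives a formula $\Psi$ of polynomial length expressing acceptance.

Our sentence says that there are parameters for which the $\mu$'s are pairwise coprime non-units, the order is linear, $\rho$ selects roots, every $T\subseteq U$ has a representative, and $\Psi$ holds. Parameters with the first four properties exist. The codings above work for any parameters with those properties. So the sentence is true in $\overline{\mathbb Z}$ exactly when $w$ is accepted. ∎

## 3 Appendix: Inequalities at Roots and the Proof of Theorem 3

We may assume $1,z\in\mathcal Q$. We first determine which combinations of inequalities hold at the roots of one polynomial, and then reduce the general case to this.

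**Inequalities at roots.** Let $f$ be a truncation of a member of $\mathcal Q$, of degree $e\ge1$ in $z$, whose leading coefficient is non-zero at $u$. Suppose we are given conditions $|g_i|>|h_i|$, for $1\le i\le r$, with $g_i,h_i\in\mathbb Z[u,z]$. We want the list of their truth vectors at the roots of $f(u,\cdot)$.

For each index set $I$ with $|I|\le1+\log_2e$, form the perturbed resultant
$$R_I=\operatorname{Res}_z\Bigl(f,\ X\prod_{i\in I}(h_i+\varepsilon)-\sum_{i\in I}T_ig_i\prod_{j\in I\setminus\{i\}}(h_j+\varepsilon)\Bigr).$$
Extend the valuation so that $|\varepsilon|$ is smaller than every non-zero value of $K$, and use the Gauss valuation in the $T_i$. As a polynomial in $X$, $R_I$ has one root for each root $\rho$ of $f$, counted with multiplicity. Its absolute value is
$$\max_{i\in I}\ \frac{|g_i(\rho)|}{|h_i(\rho)+\varepsilon|}.$$
This exceeds $1$ exactly when some condition in $I$ holds at $\rho$.

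By the Newton polygon, the number of such roots is $e-j$, where $j$ is the last index at which the coefficient of $X^j$ has maximal absolute value. This index is determined by the pattern of the coefficients of $R_I$ with respect to $X,\varepsilon,T$, which lie in $\mathbb Z[u]$. Inclusion-exclusion then counts the roots with any prescribed truth values on $I$.

These counts determine the full truth vectors. Suppose we know the set $W$ of vectors for the first $i$ conditions, so that $|W|\le e$. Repeatedly choose a non-constant coordinate and keep the smaller side. This isolates some $w\in W$ using at most $\log_2e$ coordinates. The counts for these coordinates, together with coordinate $i+1$, tell us how many roots extend $w$ in each way. Subtract those roots from all counts and repeat with $W\setminus\{w\}$. We obtain the vectors for $i+1$ conditions.

**Arbitrary points.** Write $f(\rho+Z)=\sum_if^{[i]}(\rho)Z^i$. Given $z$, choose a root $\rho$ nearest to $z$ among the roots of the non-zero $f(u,\cdot)$, $f\in\mathcal Q$. Put $\delta=|z-\rho|$. Every root $\rho'$ satisfies $|z-\rho'|=\max(\delta,|\rho-\rho'|)$. Therefore
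$$|f(z)|=\max_i|f^{[i]}(\rho)|\,\delta^i\qquad\text{for all }f\in\mathcal Q.$$
Conversely, the residue field is infinite. So for every root $\rho$ and every $\delta\in|K|$, some $z$ satisfies these equalities.

The **breakpoints** at $\rho$ are the values
$$\bigl|f^{[i]}(\rho)/g^{[j]}(\rho)\bigr|^{1/(j-i)},$$
where $f,g\in\mathcal Q$, $i<j$, and both coefficients are non-zero. The pattern of $(u,z)$ is determined by the pattern of the Taylor coefficients at $\rho$, and the position of $\delta$ relative to $0$ and the breakpoints. Every position occurs, because the value group is divisible and non-trivial.

Comparing two breakpoints amounts to comparing two products of powers of Taylor coefficients. So we need only the truth vectors, at the roots, of $B^{O(1)}$ inequalities between polynomials of degree $B^{O(1)}$. The first part of the proof supplies these.

Let $\mathcal Q'$ consist of the coefficients in $z$ of the members of $\mathcal Q$, which identify the correct truncations, together with the coefficients of all the $R_I$. There are $B^{O(\log B)}$ resultants. Each has $l+O(\log B)$ variables, and its degree and coefficient length are $((l+1)B)^{O(1)}$. All the computations thus take time $2^{((l+1)\log B)^{O(1)}}$. ∎
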